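\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[ruled,noend,resetcount,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newcommand{\ED}{\mathsf{ED}}
\newcommand{\cut}{\mathsf{cut}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\ceil}[1]{\lceil #1 \rceil}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\alt}[1]{\langle #1 \rangle}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ohtilde}{\tilde{\Oh}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Match}{\mathsf{Match}}
\newcommand{\Count}{\mathsf{Count}}
\newcommand{\Verify}{\mathsf{Verify}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
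\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Almost-Optimal Sublinear-Time Algorithms\\ for Gap Edit Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $k$ vs $K$ gap edit distance problem asks whether two strings of length at most $n$ are at edit distance at most $k$ or greater than $K$.
For every constant $\eps>0$ and all $K\ge k^{1+\eps}$, we solve it in time $\Ohtilde\big(\frac nK+k^{\eps}\sqrt{nk/K}\big)$.
We also prove that $\Omega\big(\frac nK+\sqrt{nk/K}\big)$ queries are necessary for all $k\le K\le \frac n{40}$, even for adaptive algorithms.

For the quadratic gap, the running time is $\Ohtilde\big(\frac n{k^2}+k^\eps\sqrt{n/k}\big)$.
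This improves on the $\Ohtilde(\frac nk+k^2)$ bound of Kociumaka and Saha [FOCS 2020] and on the $\Ohtilde(n/k^{1.5})$ bound of Goldenberg, Kociumaka, Krauthgamer, and Saha [FOCS 2022].
For the $k$ vs $k^{1+o(1)}$ gap, we obtain time $(\frac nk+\sqrt n)\cdot n^{o(1)}$ for every $k$.
This answers a question of Bringmann, Cassis, Fischer, and Kociumaka [SODA 2024], whose algorithm takes $\Oh(\frac nk+k^{2+o(1)})$ time.
Along the way, we obtain a non-adaptive algorithm running in $\Oh(n^{1+\eps}\sqrt k/K)$ time, which almost matches the known lower bound for non-adaptive algorithms.
\end{abstract}

\section{Introduction}
The edit distance $\ED(X,Y)$ of two strings is the smallest number of single-character insertions, deletions, and substitutions that turn $X$ into $Y$~\cite{Lev65}.
For strings of length at most $n$, it can be computed in $\Oh(n^2)$ time, and in $\Oh(n+k^2)$ time if it does not exceed $k$~\cite{LV88}.
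No exact algorithm runs in $n^{2-\Omega(1)}$ time unless the Strong Exponential Time Hypothesis fails~\cite{BI18}.

Approximation is much cheaper.
Subpolynomial~\cite{AO12}, polylogarithmic~\cite{AKO10}, and constant factors~\cite{AN20} are all achievable in $\Oh(n^{1+\eps})$ time, the last following the truly subquadratic algorithm of~\cite{CDGKS18}.
For factors arbitrarily close to one, Mao and Rubinstein~\cite{MR26} achieved time $n^2/2^{\log^{\Omega(1)}n}$, and a recent preprint~\cite{OAI26} reports time $n^{1+o(1)}$.

This paper concerns algorithms that read only a small part of the input.
They solve the \emph{$k$ vs $K$ gap edit distance problem}: given random access to $X$ and $Y$, return YES if $\ED(X,Y)\le k$ and NO if $\ED(X,Y)>K$.
Sublinear-time algorithms for this problem go back to Batu et al.~\cite{BEKMRRS03}.
Despite a long series of improvements~\cite{AO12,GKS19,KS20,BCR20,BCFN22,GKKS22,BCFK24}, its complexity has been known only in restricted ranges of the parameters.

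\subsubsection*{Results on Gap Edit Distance}
The usual benchmark is the \emph{quadratic gap} $K=\Theta(k^2)$.
Goldenberg, Krauthgamer, and Saha~\cite{GKS19} solved this case in $\Ohtilde(\frac nk+k^3)$ time.\footnote{The $\Ohtilde$ notation hides factors polylogarithmic in $n$. Their exponents may depend on the constant $\eps$.}
Kociumaka and Saha~\cite{KS20} reduced the time to $\Ohtilde(\frac nk+k^2)$ and asked for the true time and query complexity.
Independently, Brakensiek, Charikar, and Rubinstein~\cite{BCR20} achieved $\Ohtilde(n/\sqrt k)$.

Two later lines of work form the state of the art.
Goldenberg, Kociumaka, Krauthgamer, and Saha~\cite{GKKS22} studied \emph{non-adaptive} algorithms, which fix the queried positions in advance.
For $K=k^c$ with constant $c>1$, they showed that $\tilde\Theta(n\sqrt k/K)$ such queries are necessary and sufficient.
Their running time matches this bound for $c\ge1.5$ and is $\Ohtilde(nk^2/K^2)$ for $c<1.5$.
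Using adaptive queries, Bringmann, Cassis, Fischer, and Nakos~\cite{BCFN22} solved the $k$ vs $k^{1+o(1)}$ problem in $\Oh(\frac nk+k^{4+o(1)})$ time.
Bringmann, Cassis, Fischer, and Kociumaka~\cite{BCFK24} improved this to $\Oh(\frac nk+k^{2+o(1)})$, and they obtained time $(\frac nK+\sqrt{nk}+k^2)\cdot n^{o(1)}$ for polynomial gaps.
The known lower bounds for adaptive algorithms are $\Omega(\frac nK)$ in general, $\Omega(\sqrt k)$ for $K=\Theta(n)$~\cite{BEKMRRS03}, and $\sqrt n/n^{o(1)}$ for subpolynomial gaps~\cite{BEKMRRS03,AN10}.

\paragraph*{$k$ vs $K$ Gap Edit Distance}
For every constant $\eps>0$ and all $K\ge k^{1+\eps}$, we solve the problem in time
\[\Ohtilde\Big(\frac nK+k^{\eps}\sqrt{\frac{nk}{K}}\Big)\]
(Theorem~\ref{thm:main}), and we show that every algorithm needs $\Omega(\frac nK+\sqrt{nk/K})$ queries when $K\le\frac n{40}$ (Theorem~\ref{thm:lb}).
This determines the exponent of the time and query complexity for all polynomial gaps.
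If $kK\le n^{1-\Omega(1)}$, the two bounds agree up to polylogarithmic factors.

\paragraph*{Quadratic Gap Edit Distance}
For $K=\Theta(k^2)$, the running time is $\Ohtilde(\frac n{k^2}+k^\eps\sqrt{n/k})$, which settles the question of~\cite{KS20} up to a factor $\Ohtilde(k^\eps)$.
At $k=n^{1/3}$, for example, the exponent of $n$ is $\frac23$ in~\cite{KS20,BCFK24} and $\frac12$ in~\cite{GKKS22}, whereas the correct exponent is $\frac13$.

\paragraph*{$k$ vs $k^{1+o(1)}$ Gap Edit Distance}
Letting $\eps$ tend to zero gives time $(\frac nk+\sqrt n)\cdot n^{o(1)}$ (Corollary~\ref{cor:subpoly}).
Whether this bound is achievable is the first open question of~\cite{BCFK24}.
For $k\ge\sqrt n$, none of the algorithms above runs in $n^{1-\Omega(1)}$ time at this gap.

\paragraph*{Non-Adaptive Algorithms}
One of our subroutines yields a non-adaptive algorithm with running time $\Oh(n^{1+\eps}\sqrt k/K)$ for all $K\ge k^{1+\eps}$ (Theorem~\ref{thm:nonadaptive}).
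Up to the factor $n^\eps$, this closes the gap between time and query complexity left open in~\cite{GKKS22} for $1<c<1.5$.

\subsection*{Technical Overview}
We replace edit distance with a recursive relaxation that has a constant number of levels and a branching factor $B\approx k^{\eps/5}$.
A set $S$ of positions of $X$ is \emph{good at level $h$} for a shift $s$ if it can be cut into roughly $B$ pieces, each of which is very short or is good at level $h-1$ for a shift within roughly $B^{h-1}$ of $s$.
At level $0$, the characters must match exactly.
Edit distance at most $B^{h-1}$ implies goodness, and goodness implies edit distance $\Ohtilde(B^h)$.
The relaxation resembles the tree distance of Andoni, Krauthgamer, and Onak~\cite{AKO10}, and its levels mirror the recursion of~\cite{GKKS22}.
Our main procedure approximately finds \emph{all} good shifts in a range of length $r\ge B^h$.
Up to a factor $B^{\Oh(1)}$ in the second term, it takes time $|S|/B^h+\sqrt{|S|r/B^h}$.
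The point is that this factor does not grow with $h$.

To verify a single shift, we sample blocks of all lengths at a rate of about $1/B$, as in~\cite{GKKS22}.
Every sampled block needs a nearby shift, and searching for each of them separately is too slow.
However, about $B$ shifts serve all the blocks.
We therefore arrange the sampled blocks into $\Ohtilde(B)$ groups, chosen adaptively, and make one recursive call per group.
Spreading $|S|/B$ positions over $\Ohtilde(B)$ calls preserves both terms of the running time.
A failed verification produces a \emph{witness}: a block that fits no nearby shift.

We can afford only $\Ohtilde(1)$ verifications, so the main task is to infer the status of all the other shifts.
The algorithms of~\cite{GKS19,KS20,BCFN22,BCFK24} use exact periodicity for such inferences, and they pay for it by reading whole fragments of length $\Theta(k)$.
We use a more robust property: if $a$, $b$, and $c$ are good shifts, then so is $a-b+c$, with slightly worse parameters.
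The algorithm repeatedly picks a candidate that is not a short alternating sum of verified shifts.
If the candidate fails, we test all shifts on its witness and discard those that fail there.
The thresholds are set so that the failed candidate is not a short alternating sum of the survivors.
By the pigeonhole principle, any $2\log n$ shifts satisfy an alternating linear relation.
The last shift in such a relation cannot occur among the successes, and the first cannot occur among the failures.
Thus, there are only $\Oh(\log n)$ rounds of either kind.
This is the usual bound on the size of a dissociated set~\cite{TV06}, applied in both directions.

A long witness is handled recursively.
A witness shorter than $r$ must be extended to a window of length $\Ohtilde(r)$, since alternating sums move positions by that much.
For such windows, we develop a non-adaptive algorithm that clusters similar windows of a string while reading about a $B^{-h/2}$ fraction of it.
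Like Andoni and Onak~\cite{AO12}, we represent similarity by a sparse graph and re-embed this graph after every step.
We use the $\ell_\infty$ norm, combining the embedding of Bourgain and Matou\v{s}ek~\cite{Bou85,Mat96} with a splitting argument of Indyk~\cite{Ind01}.
In this norm, small errors in many blocks do not add up.
The sample is periodic modulo a random prime, as in the work of Chan et al.~\cite{CGKKP20}, and the birthday paradox lets each level keep only a $1/\sqrt B$ fraction of the positions.

The elimination of candidates raises the approximation loss to a constant power at every level.
This is why all our subroutines approximate the relaxation rather than edit distance itself.
Their losses stay polylogarithmic, and the factor $B$ separating the two notions is paid only once.

\subsubsection*{Organization}
Section~\ref{sec:prelim} fixes the notation.
Section~\ref{sec:main} defines the relaxation and derives the main theorem from Proposition~\ref{prp:shifts}.
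Section~\ref{sec:windows} presents the clustering of windows and the non-adaptive algorithm.
Section~\ref{sec:shifts} proves Proposition~\ref{prp:shifts}, and Section~\ref{sec:lb} proves the lower bound.

\subsubsection*{Further Remarks}
Bounds of the same shape were known for two related problems.
Andoni and Nguyen~\cite{AN10} obtained time $\Ohtilde(\frac nk+\sqrt n)$ for strings without repeated characters.
Jin and Kociumaka~\cite{JK25} obtained time $\Ohtilde(\frac nK+\sqrt{nr/K})$ for deciding whether a pattern matches exactly at one of $r$ consecutive shifts or has more than $K$ mismatches at each of them.
Their adaptive tester neither tolerates errors in the YES case nor reports all matching shifts, and our recursion needs both features.

We do not remove the factor $k^\eps$, and the $o(1)$ terms in Corollary~\ref{cor:subpoly} decay very slowly.
In particular, the results of~\cite{BCFN22,BCFK24} for smaller gaps, such as polylogarithmic ones, are not subsumed.
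Their question of a constant gap in time $n^{o(1)}\cdot(\frac nk+k^{\Oh(1)})$, stated in~\cite{BCFK24}, is not resolved here.

\section{Preliminaries}\label{sec:prelim}
All intervals consist of integers, and we write $[a\dd b)$ and $[a\dd b]$ for half-open and closed ones.
For $S\sub\Z$ and $\rho\ge0$, the set $S^{+\rho}$ consists of the integers within distance $\rho$ of some element of~$S$.
We write $S+s=\{x+s:x\in S\}$.
If $m$ is a power of two, an \emph{$m$-cell} is an interval $[jm\dd(j+1)m)$ with $j\in\Z$.
A union of $m$-cells is represented by their sorted list.
Logarithms are binary.

\paragraph*{Input}
The strings $X$ and $Y$ have known lengths, and $n=\max(|X|,|Y|)$.
We work in the word RAM, with every character fitting in a word, and we assume that $n$ exceeds a suitable constant.
It is convenient to place both inputs in one infinite string $Z$.
Let $D\in[n^2\dd2n^2)$ be a power of two.
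We set $Z[x]=X[x]$ for $x\in[0\dd|X|)$ and $Z[D+y]=Y[y]$ for $y\in[0\dd|Y|)$.
All other positions, including the negative ones, hold a fresh character $\$$.
For an interval $I$, we denote the corresponding fragment by $Z[I]$.
All positions and all sizes below are bounded by a fixed polynomial in $n$.

\paragraph*{Conventions}
An event holds \emph{with high probability} if it fails with probability at most $n^{-c}$, where the constant $c$ can be made arbitrarily large.
Running times are expected values, and their bounds hold even when subroutines err.
Stopping slow runs and taking a majority vote makes the bound of Theorem~\ref{thm:main} hold in the worst case.
Random subsets are generated by skipping geometrically distributed gaps, in time nearly linear in their size.

A \emph{polylogarithmic parameter} is a positive integer bounded by $\log^{\Oh(1)}n$.
Several statements assert that for every polylogarithmic $\lambda$ there is a polylogarithmic $\Lambda$ with some property.
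Such a $\Lambda$ is an explicit function of $\lambda$, $n$, the error exponent $c$, and the constant $H$ introduced next.
It depends on nothing else.

\section{Gap Edit Distance via Relaxed Alignments}\label{sec:main}
Fix a constant integer $H\ge1$ and a power of two $B\ge2$ with $B^H\le n$.
For each \emph{level} $h\in[0\dd H]$, let $\theta_h=B^{h-1}$, and let $\Gamma_h$ be the set of multiples of $\ceil{\theta_h}$.
Note that $\theta_0<1$ and $\Gamma_0=\Gamma_1=\Z$.

\begin{definition}\label{def:good}
Let $S\sub\Z$ be finite, let $s\in\Z$, and let $\lambda\ge1$ be an integer.
The pair $(S,s)$ is \emph{$(0,\lambda)$-good} if $Z[x]=Z[x+s]$ for all $x\in S$.
For $h\ge1$, we define the following.
\begin{itemize}
\item $(S,s)$ is \emph{$(h,\lambda)$-matched} if $(S,s')$ is $(h-1,\lambda)$-good for some $s'$ with $|s'-s|\le\lambda\theta_h$.
\item $\cut_h^\lambda(S,s)$ is the minimum size of a set $C\sub\Z$ of \emph{cuts} such that $(S\cap I,s)$ is $(h,\lambda)$-matched for every interval $I$ disjoint from $C^{+\lambda\theta_h}$.
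\item $(S,s)$ is \emph{$(h,\lambda)$-good} if $\cut_h^\lambda(S,s)\le\lambda B$.
\end{itemize}
\end{definition}

\begin{fact}\label{fct:basic}
The following statements hold.
\begin{enumerate}[label={\rm(\alph*)}]
\item Shrinking $S$ or increasing $\lambda$ preserves being good or matched, and it does not increase $\cut_h^\lambda(S,s)$.
\item $\cut_h^\lambda(S,s)=0$ if and only if $(S,s)$ is $(h,\lambda)$-matched. This is the case if $S=\emptyset$ or $s=0$.
\item\label{it:round} If $(S,s)$ is $(h,\lambda)$-matched, then $(S,s')$ is $(h-1,\lambda+1)$-good for some $s'\in\Gamma_{h-1}$ with $|s'-s|\le(\lambda+1)\theta_h$.
\end{enumerate}
\end{fact}
\begin{proof}
The first two parts follow by induction on $h$.
The third is immediate for $h=1$.
For $h\ge2$, rounding $s'$ to $\Gamma_{h-1}$ changes it by at most $\theta_{h-1}$, so every $(h-1,\lambda)$-matched pair with this shift stays $(h-1,\lambda+1)$-matched.
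\end{proof}

We use the first two parts without further mention.
The next two lemmas relate goodness to edit distance.

\begin{lemma}\label{lem:yes}
If $\ED(X,Y)\le\theta_h$, then $([-\frac D4\dd\frac D4],D)$ is $(h,1)$-good.
\end{lemma}
\begin{proof}
Fix an optimal alignment.
Charge each deletion and substitution to the affected position of $X$.
Charge each insertion to the next position of $X$, or to $|X|$ if there is none.
Let $e(I)$ be the number of edits charged to $I$.
Let $\sigma(x)$ be $D$ plus the number of insertions minus the number of deletions charged to positions up to $x$.
Then $\sigma$ varies by at most $e(I)$ on an interval $I$, and $Z[x]=Z[x+\sigma(x)]$ for every uncharged $x\in[-\frac D4\dd\frac D4]$.

It suffices to prove the following by induction on $h$: if an interval $I\sub[-\frac D4\dd\frac D4]$ satisfies $e(I)\le\theta_h$ and $|\sigma(x)-s|\le\theta_h$ for all $x\in I$, then $(I,s)$ is $(h,1)$-good.
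For $h=0$, we have $e(I)=0$ and $\sigma=s$ on $I$, as required.
For $h\ge1$, scan $I$ and place a cut whenever the charge accumulated since the previous cut exceeds $\theta_{h-1}$.
There are at most $B$ cuts.
A non-empty interval $I'\sub I$ without cuts has $e(I')\le\theta_{h-1}$.
By induction, $(I',\sigma(\min I'))$ is $(h-1,1)$-good, so $(I',s)$ is $(h,1)$-matched.
\end{proof}

\begin{lemma}\label{lem:no}
If $I$ is an interval and $(I,s)$ is $(h,\lambda)$-good, then $\ED(Z[I],Z[I+s])\le(9\lambda^2B)^h$.
\end{lemma}
\begin{proof}
The case $h=0$ is clear, so let $h\ge1$ and $\phi=(9\lambda^2B)^{h-1}\ge\theta_h$.
Let $C$ be an optimal set of cuts.
The set $C^{+\lambda\theta_h}$ has at most $3\lambda^2B\theta_h$ positions, which we handle by substitutions.
The rest of $I$ consists of at most $2\lambda B$ intervals $I'$.
Each of them satisfies $\ED(Z[I'],Z[I'+s])\le\phi+2\lambda\theta_h$, by induction and because changing the shift by one costs at most two edits.
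The total is at most $7\lambda^2B\theta_h+2\lambda B\phi\le9\lambda^2B\phi$.
\end{proof}

We need two more properties in later sections.
The first bounds the number of cuts by a quantity that sampling can detect.
The second is a triangle inequality in which each step may be traversed in either direction.

\begin{lemma}\label{lem:cells}
Let $h\ge1$, let $m_0\le m_1$ be powers of two with $m_0\le\lambda\theta_h$, and let $S\sub[-m_1\dd m_1)+v$ for an integer $v$.
Suppose that $(S\cap(J+v),s)$ is $(h,\lambda)$-matched for all but $f$ cells $J$ with $m_0\le|J|\le m_1$.
Then $\cut_h^\lambda(S,s)\le2f+1$.
\end{lemma}
\begin{proof}
Place a cut at $v$.
For each of the $f$ exceptional cells $J$, place cuts at the first position of $J+v$ and, if $|J|>1$, at the first position of its right half.
Consider a non-empty interval $I\sub[-m_1\dd m_1)+v$ at distance more than $\lambda\theta_h$ from all cuts.
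Since $v\notin I$, there is a shortest cell $J$ with $m_0\le|J|\le m_1$ and $I\sub J+v$.
If $|J|=m_0$, the first position of $J+v$ is within distance $m_0$ of $I$.
Otherwise, $I$ meets both halves of $J+v$.
In either case $J$ is not exceptional, so $(S\cap I,s)$ is $(h,\lambda)$-matched.
\end{proof}

\begin{lemma}\label{lem:compose}
Let $\sigma_0=0,\sigma_1,\ldots,\sigma_j$ be integers, where $j\ge1$.
For $i\in[1\dd j]$, let $(a_i,b_i)$ be either $(\sigma_{i-1},\sigma_i)$ or $(\sigma_i,\sigma_{i-1})$, and let $\Pi_i=\big((S+a_i)^{+2j\lambda\theta_h},\,b_i-a_i\big)$.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $h\ge1$, then $\cut_h^{3j\lambda}(S,\sigma_j)\le\sum_{i=1}^j\cut_h^\lambda(\Pi_i)$.
\item If $h\ge0$ and all pairs $\Pi_i$ are $(h,\lambda)$-good, then $(S,\sigma_j)$ is $(h,3j\lambda)$-good.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (b) for $h=0$ holds because $Z[x+\sigma_{i-1}]=Z[x+\sigma_i]$ for all $x\in S$ and all $i$.
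For $h\ge1$, part (a) implies part (b).
It remains to derive (a) at level $h$ from (b) at level $h-1$.

Let $C_i$ be an optimal set of cuts for $\Pi_i$, and let $C=\bigcup_i(C_i-a_i)$.
Consider an interval $I$ disjoint from $C^{+3j\lambda\theta_h}$, and write $S'=S\cap I$.
The interval $(I+a_i)^{+2j\lambda\theta_h}$ is disjoint from $C_i^{+\lambda\theta_h}$.
Hence, $((S'+a_i)^{+2j\lambda\theta_h},s_i)$ is $(h-1,\lambda)$-good for some $s_i$ within $\lambda\theta_h$ of $b_i-a_i$.
Define $\sigma'_0=0,\sigma'_1,\ldots,\sigma'_j$ so that $b'_i-a'_i=s_i$, where $(a'_i,b'_i)$ is oriented like $(a_i,b_i)$.
Then $|\sigma'_i-\sigma_i|\le j\lambda\theta_h$ for all $i$.
Since $2\theta_{h-1}\le\theta_h$, we get $(S'+a'_i)^{+2j\lambda\theta_{h-1}}\sub(S'+a_i)^{+2j\lambda\theta_h}$.
By (b), the pair $(S',\sigma'_j)$ is $(h-1,3j\lambda)$-good, so $(S',\sigma_j)$ is $(h,3j\lambda)$-matched.
\end{proof}

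The following result, proved in Section~\ref{sec:shifts}, is the core of our algorithm.

\begin{proposition}\label{prp:shifts}
For every $h\in[0\dd H]$ and polylogarithmic $\lambda$, there exist a polylogarithmic $\Lambda$ and an algorithm with the following guarantee.
Given a power of two $r\in[B^h\dd B^H]$, a non-empty union $S$ of $r$-cells, and an interval $\Delta$ with $|\Delta|\le r$, it returns a set $A\sub\Delta\cap\Gamma_h$ such that, with high probability, every $s\in\Delta\cap\Gamma_h$ satisfies
\[(S^{+\Lambda r},s)\text{ is $(h,\lambda)$-good}\implies s\in A\implies(S,s)\text{ is $(h,\Lambda)$-good}.\]
The running time is $\Ohtilde\big(|S|/B^h+B^4\sqrt{|S|r/B^h}\big)$.
\end{proposition}

To obtain the main theorem, we apply it to a sample of blocks of all lengths, chosen as in~\cite{GKKS22}.

\begin{theorem}\label{thm:main}
For every constant $\eps>0$, there is an algorithm that, given strings $X,Y$ of length at most $n$ and integers $k\ge1$ and $K\ge k^{1+\eps}$, returns YES if $\ED(X,Y)\le k$ and NO if $\ED(X,Y)>K$.
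It is correct with high probability, and its running time is $\Ohtilde\big(\frac nK+k^\eps\sqrt{nk/K}\big)$.
\end{theorem}

\begin{algorithm}[ht]
\caption{The main algorithm}\label{alg:main}
$r:=B^H$; $m_1:=2^{\ceil{\log n}}$\;
Sample each cell $J\sub[0\dd m_1)$ with $|J|\ge r$ independently with probability $p$\;
$S:=$ the union of the sampled cells\;
\lIf{$S=\emptyset$}{\Return YES}
$A:=$ the output of Proposition~\ref{prp:shifts} for $h=H$, $\lambda=1$, $r$, $S$, and $\Delta=\{D\}$\;
\lIf{$D\in A$}{\Return YES}
\lElse{\Return NO}
\end{algorithm}

\begin{proof}
If $K\ge n$, we return YES, so assume that $K<n$.
Let $d=\ceil{5/\eps}$ and $H=d+1$, and let $B\ge2$ be the smallest power of two with $\theta_H=B^d\ge k$.
Then $B=\Oh(k^{\eps/5})$ and $B^H=\Oh(kB)$.
Let $\Lambda$ be given by Proposition~\ref{prp:shifts} for $h=H$ and $\lambda=1$.
Set $\phi=(9\Lambda^2B)^H$ and $p=\frac{c\phi\log n}{K}$ for a sufficiently large constant $c$.

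If $p>1$, then $k^{1+\eps}\le K=\Ohtilde(k^{1+\eps/5})$, so $K=\Ohtilde(1)$.
The algorithm of~\cite{LV88} then takes $\Oh(n+k^2)=\Ohtilde(\frac nK)$ time.
Otherwise, $\Lambda B^H\le\phi\le n$, and we run Algorithm~\ref{alg:main}.

\paragraph*{YES Case}
We have $S^{+\Lambda r}\sub[-\frac D4\dd\frac D4]$.
By Lemma~\ref{lem:yes}, the pair $(S^{+\Lambda r},D)$ is $(H,1)$-good, so $D\in A$.

\paragraph*{NO Case}
Call a cell $J\sub[0\dd m_1)$ \emph{expensive} if $\ED(Z[J],Z[J+D])>\phi$, and let $f$ be the number of such cells.
Each of them is longer than $\phi\ge r$.
Starting with $[0\dd m_1)$ and repeatedly halving expensive cells, we partition $[0\dd m_1)$ into at most $f+1$ cells that are not expensive.
Erasing every $\$$ from two strings does not increase their edit distance, so $K<\ED(X,Y)\le(f+1)\phi$.
Thus $f\ge\frac K{2\phi}$, and $S$ contains an expensive cell with high probability.
By Lemma~\ref{lem:no}, the pair $(S,D)$ is then not $(H,\Lambda)$-good, so $D\notin A$.

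\paragraph*{Running time}
The expected total length of the sampled cells is $\Oh(pn\log n)=\Ohtilde(nB^H/K)$.
Listing the $r$-cells of $S$ therefore takes $\Ohtilde(\frac nK)$ time.
By Jensen's inequality, the call to Proposition~\ref{prp:shifts} takes time
\[\Ohtilde\Big(\tfrac nK+B^4\sqrt{nB^H/K}\Big)=\Ohtilde\Big(\tfrac nK+B^{4.5}\sqrt{nk/K}\Big)=\Ohtilde\Big(\tfrac nK+k^\eps\sqrt{nk/K}\Big).\qedhere\]
\end{proof}

\begin{corollary}\label{cor:subpoly}
There is a function $\eps(n)=o(1)$ such that, for all $k\ge 1$ and $K\ge k^{1+\eps(n)}$, the $k$ vs $K$ gap edit distance problem can be solved with high probability in time $(\frac nK+\sqrt{nk/K})\cdot n^{o(1)}$.
In particular, the $k$ vs $k^{1+o(1)}$ problem can be solved in time $(\frac nk+\sqrt n)\cdot n^{o(1)}$.
\end{corollary}
\begin{proof}
For $\eps=1/j$, the factor hidden in Theorem~\ref{thm:main} is at most $n^{1/j}$ once $n\ge n_j$, where $n_1<n_2<\cdots$ is a computable sequence.
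Choose an efficiently computable function $j(n)\to\infty$ that grows slowly enough to ensure $n\ge n_{j(n)}$ for large $n$, and use $\eps(n)=1/j(n)$.
\end{proof}

\section{Non-Adaptive Clustering of Windows}\label{sec:windows}
A \emph{clustering} of $N$ objects is a family of possibly overlapping sets of these objects, called \emph{clusters}, with total size at most $3N$.
Two objects are \emph{linked} if some cluster contains both.
The \emph{incidence graph} of a family of sets joins each set to its elements.

\begin{proposition}\label{prp:windows}
For every $h\in[0\dd H]$ and polylogarithmic $\lambda$, there exist a polylogarithmic $\Lambda$ and non-adaptive algorithms for the following tasks.
The input consists of an integer $\ell$ with $\theta_h\le\ell=\Ohtilde(B^H)$ and a finite set $V\sub\Gamma_h$.
Let $W_v=[v\dd v+\ell)$ and $U=\bigcup_{v\in V}W_v$.
The guarantees hold with high probability for all $v,v'\in V$.
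\begin{enumerate}[label={\rm(\alph*)}]
\item In time $\Ohtilde(B^3|U|/\sqrt{B^h})$, compute a clustering of $V$ such that
\[(W_v,v'-v)\text{ is $(h,\lambda)$-good}\implies v,v'\text{ are linked}\implies(W_v,v'-v)\text{ is $(h,\Lambda)$-good}.\]
\item For $h\ge1$ and a given $\nu\in[1\dd2\lambda B]$, in time $\Ohtilde(B^3|U|/\sqrt{\nu B^{h-1}})$, compute a clustering of $V$ such that
\[\cut_h^\lambda(W_v,v'-v)\le\nu\implies v,v'\text{ are linked}\implies\cut_h^\Lambda(W_v,v'-v)\le\Lambda\nu.\]
\end{enumerate}
\end{proposition}

The factor hidden in the bound on $\ell$ affects the running time but not $\Lambda$.
Before proving the proposition, we note a consequence.

\begin{theorem}\label{thm:nonadaptive}
For every constant $\eps>0$ and all $k\ge 1$ and $K\ge k^{1+\eps}$ with $K<n$, the $k$ vs $K$ gap edit distance problem can be solved with high probability by a non-adaptive algorithm in time $\Oh(n^{1+\eps}\sqrt k/K)$.
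\end{theorem}
\begin{proof}
We may assume that $\eps\le\frac12$.
If $K\le n^\eps$, we read both strings and use~\cite{LV88}.
Otherwise, $K/k\ge n^{\eps^2/2}$.
Let $H=\ceil{10/\eps^2}$, let $B$ be the largest power of two with $B^H\le n$, and let $h\ge1$ be the smallest integer with $B^{h-1}\ge k$.
Then $B^h\le kB^2\le K/n^{\Omega(1)}$, and in particular $h\le H$.

Take $\Lambda$ from Proposition~\ref{prp:windows}(a) for level $h$ and $\lambda=1$.
Sample cells as in Algorithm~\ref{alg:main}, with $r=B^h$, $\phi=(9\Lambda^2B)^h$, and $p=\frac{c\phi\log n}K\le1$.
For each sampled cell $J$, cluster $V=\{\min J,\min J+D\}$ with $\ell=|J|=\Oh(B^H)$.
Return YES if and only if all these pairs are linked.
Correctness follows from Lemmas~\ref{lem:yes} and~\ref{lem:no} as in the proof of Theorem~\ref{thm:main}.
The sampled cells have expected total length $\Ohtilde(nB^h/K)$, so the time is $\Ohtilde(B^3n\sqrt{B^h}/K)=\Ohtilde(B^4n\sqrt k/K)$.
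Finally, $B^4\le n^{\eps/2}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prp:windows}}
We start with three lemmas that do not involve strings.
The first adapts the separator argument of Indyk~\cite{Ind01}.

\begin{lemma}\label{lem:linf}
Given $N$ points in $\Z^d$, one can compute in $\Ohtilde((d+1)N)$ time a clustering such that points at $\ell_\infty$ distance at most $1$ are linked and linked points are at $\ell_\infty$ distance $\Oh(\log^2n)$.
\end{lemma}
\begin{proof}
Let $\eta=1/\log(2N)$ and $R=\ceil{\log_{1+\eta}N}+1$.
We process a set $P$ of points recursively.
If every coordinate varies by at most $2R$ on $P$, we output $P$ as a cluster.
Otherwise, pick a coordinate whose minimum $x$ and maximum $x'$ differ by more than $2R$.
By symmetry, we may assume that at most half of the points have this coordinate in $[x\dd x+R]$.
Let $a_j$ count the points whose coordinate is at most $x+j$.
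Since $a_0\ge1$ and $a_R\le N$, there is $j\in[0\dd R)$ with $a_{j+1}\le(1+\eta)a_j$.
We recurse on the set $P_1$ of points with coordinate at most $x+j+1$ and on the set $P_2$ of points with coordinate at least $x+j+1$.
Any two points of $P$ at distance at most $1$ lie together in $P_1$ or in $P_2$.

We have $|P_1|\le\min(\frac12|P|,(1+\eta)a_j)$ and $|P_2|=|P|-a_j$.
Hence, the potential $\Phi(P)=|P|(1+\eta)^{\log|P|}$ satisfies $\Phi(P_1)+\Phi(P_2)\le\Phi(P)$.
The total size of the clusters is thus at most $N(1+\eta)^{\log N}\le3N$.
Moreover, a split decreases the sum of $\Phi(P)\log|P|$ over the current sets by at least $\Phi(P_1)\ge|P_1|$.
The sizes $|P_1|$ therefore add up to at most $3N\log N$.
We store $P$ in one balanced search tree per coordinate, with subtree sizes.
A split builds new trees for $P_1$ and obtains those for $P_2$ by deletions, in $\Ohtilde(d|P_1|)$ time.
\end{proof}

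For an undirected unweighted graph $G$, let $|G|$ be its total number of vertices and edges.
The \emph{distance} between two tuples of vertices $(u_i)_i$ and $(u'_i)_i$ is $\max_i\dist_G(u_i,u'_i)$, or $0$ if the tuples are empty.

\begin{lemma}\label{lem:tuples}
There is an integer $\gamma=\Oh(\log^3n)$ with the following property.
Given a graph $G$ and $N$ objects, each labeled with a $d$-tuple of vertices, one can compute in $\Ohtilde(|G|+(d+1)N)$ time a clustering such that objects at distance at most $3$ are linked and, with high probability, linked objects are at distance at most $\gamma$.
\end{lemma}
\begin{proof}
We use the embedding of~\cite{Bou85,Mat96}.
Let $R'$ be the distance bound of Lemma~\ref{lem:linf}, let $\rho=3(R'+1)$, and take $\gamma\ge2\rho(\log|G|+2)$.
For each $i\in[1\dd\ceil{\log|G|}+1]$, draw $\Theta(\log n)$ sets $A$ of vertices at rate $2^{-i}$.
Each set defines a coordinate $u\mapsto\floor{\frac13\min(\gamma,\dist_G(u,A))}$, computed by breadth-first search.
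Vertices at distance at most $3$ differ by at most $1$ in every coordinate.

Suppose that $\dist_G(u,u')>\gamma$, and let $N_j$ be the set of vertices within distance $j\rho$ of $u$ or $u'$.
Some $j\le\log|G|$ satisfies $|N_{j+1}|\le2|N_j|$.
If the rate is between $\frac1{4|N_j|}$ and $\frac1{2|N_j|}$, then with constant probability $A\cap N_{j+1}$ consists of a single vertex, which belongs to $N_j$.
In that event, one of $u,u'$ is within distance $j\rho$ of $A$, and the other is farther than $(j+1)\rho$ from $A$.
Thus, with high probability, $u$ and $u'$ differ by more than $R'$ in some coordinate.
It remains to concatenate the coordinates of the $d$ vertices of each object and apply Lemma~\ref{lem:linf}.
\end{proof}

\begin{lemma}\label{lem:sliding}
Given a graph $G$, sequences of vertices with total length $N$, and an integer $M\ge1$, one can cluster all length-$M$ fragments of these sequences in $\Ohtilde(|G|+M^{1/H}N)$ time so that fragments at distance at most $3$ are linked and, with high probability, linked fragments are at distance at most $\gamma^H$.
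\end{lemma}
\begin{proof}
Let $b=\ceil{M^{1/H}}$, $M_i=\min(M,b^i)$, and $G_0=G$.
For $i=1,\ldots,H$, cover each fragment of length $M_i$ by $b$ fragments of length $M_{i-1}$ at fixed offsets.
This labels it with a $b$-tuple of vertices of $G_{i-1}$.
Apply Lemma~\ref{lem:tuples}, and let $G_i$ be the incidence graph of the resulting clustering.
By induction, fragments at distance at most $3$ are linked in every round.
If two fragments are linked in round $i>1$, their corresponding parts are joined by chains of at most $\gamma$ links from round $i-1$.
By induction and the triangle inequality, they are at distance at most $\gamma^i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:windows}]
For $h=0$, part (a) asks to group equal windows.
We read $Z$ on $U$ and sort the suffixes of the resulting fragments, computing longest common prefixes of neighbors, in $\Ohtilde(|U|)$ time.
For $h\ge1$, part (a) follows from part (b) with $\nu=\lambda B$, after multiplying $\Lambda$ by $\lambda$.
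It remains to derive (b) at level $h$ from (a) at level $h-1$.

Let $\Lambda_0$ be given by (a) for level $h-1$ and parameter $\lambda+1$, and let $w=(\lambda+1)\theta_h$.
For a power of two $m$, consider the following graph on $\Z$, used only in the analysis.
Positions $u,u'$ are joined by a \emph{step} if $|u-u'|\le w$.
They are joined by a \emph{jump} if both $([u\dd u+3m),u'-u)$ and $([u'\dd u'+3m),u-u')$ are $(h-1,\Lambda_0)$-good.
Let $\delta_m$ be the distance in this graph; it does not depend on any random choices.
Let $\tau=\gamma^{H+2}$, let $m_0$ be the smallest power of two with $m_0\ge3\tau(w+\Lambda_0\theta_h)$, and let $\Lambda_1=m_0/\theta_h$.
Note that $\Lambda_1$ is polylogarithmic.

\begin{claim}\label{clm:core}
If $m\ge m_0$ and $\delta_m(u,u')\le\tau$, then $([u+m\dd u+2m),u'-u)$ is $(h,\Lambda_1)$-matched.
\end{claim}
\begin{proof}
Let $S=[u+m\dd u+2m)$.
Suppose that a shortest path from $u$ to $u'$ has $j$ jumps, and let $\sigma_i$ be the total displacement of the first $i$ of them.
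The $i$th jump starts at a position $u_i$ within $\tau w$ of $u+\sigma_{i-1}$.
Hence, $[u_i\dd u_i+3m)$ contains $(S+\sigma_{i-1})^{+2j\Lambda_0\theta_{h-1}}$.
By Lemma~\ref{lem:compose}(b), or trivially if $j=0$, the pair $(S,\sigma_j)$ is $(h-1,3\tau\Lambda_0)$-good.
Finally, $3\tau\Lambda_0\le\Lambda_1$ and $|\sigma_j-(u'-u)|\le\tau w\le\Lambda_1\theta_h$.
\end{proof}

Let $z=\ceil{c\gamma\nu\log n}$ and $Q=\ceil{c'z\log^2n}$ for sufficiently large constants $c$ and $c'$.
Note that $Q=\Ohtilde(B)$.
A \emph{scale} is a power of two $m$ with $m_0\le m\le\frac\ell{4Q}$.
For a scale $m$ and a prime $q\in[Q\dd2Q]$, let $M=\floor{(\ell/m-2)/q}\ge1$.
For $y\in[0\dd qM)$, the $y$th \emph{block} of $v\in V$ is $[v+ym\dd v+(y+3)m)\sub W_v$.
Define
\[E_\alpha(v,v')=\{y\bmod q\;:\;y\in[0\dd qM)\text{ and }\delta_m(v+ym,v'+ym)>\alpha\}.\]
The triangle inequality for $\delta_m$ yields
\begin{equation}\label{eq:triangle}
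E_{\alpha+\beta}(v,v'')\sub E_\alpha(v,v')\cup E_\beta(v',v'').
\end{equation}

\begin{claim}\label{clm:prime}
Given $m$ and $q$, one can construct in $\Ohtilde(B^3|U|/\sqrt{\nu B^{h-1}})$ time a family $\mathcal F_{m,q}$ of subsets of $V$ such that, with high probability, all $v,v'\in V$ satisfy the following.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $\cut_h^\lambda(W_v,v'-v)\le\nu$, then some set of $\mathcal F_{m,q}$ contains both $v$ and $v'$.
\item If some set of $\mathcal F_{m,q}$ contains both $v$ and $v'$, then $|E_{\tau/\gamma}(v,v')|\le z/\gamma$.
\end{enumerate}
\end{claim}
\begin{proof}
The family consists of all clusters produced by the last step of the following procedure, repeated $\Theta(\log n)$ times independently.
Arithmetic on residues is modulo $q$.
\begin{enumerate}
\item Draw two independent sets $P,P'$ of residues, each at rate $p=1/\sqrt{8\nu}$.
Call a position $u\in U\cap\Gamma_h$ \emph{active} if $\floor{u/m}\bmod q\in P\cup P'$.
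\item Let $V'$ consist of the elements of $\Gamma_{h-1}$ within distance $w$ of an active position.
Cluster $V'$ using (a) at level $h-1$, with parameter $\lambda+1$ and length $3m$.
Form a graph $G$ from the incidence graph by joining every active position to all elements of $V'$ within distance $w$.
\item Arrange the active positions into maximal arithmetic progressions with difference $qm$.
Cluster their length-$M$ fragments using Lemma~\ref{lem:sliding} with the graph $G$.
Let $G'$ be the incidence graph.
\item Let $V_a=\{v\in V:\floor{v/m}\bmod q=a\}$.
For each pair $(a,b)$ with $V_a,V_b\ne\emptyset$, let $R_{ab}=\{e\in[0\dd q):a+e\in P\text{ and }b+e\in P'\}$.
For $v\in V_a\cup V_b$ and $e\in R_{ab}$, the \emph{track} $(v+(e+iq)m)_{i\in[0\dd M)}$ consists of active positions, so it is a vertex of $G'$.
Label $v$ with its tracks for all $e\in R_{ab}$, and cluster $V_a\cup V_b$ using Lemma~\ref{lem:tuples} with the graph $G'$.
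\end{enumerate}
For fixed $(a,b)$, the set $R_{ab}$ contains each residue independently with probability $\frac1{8\nu}$.

For (i), let $v\in V_a$ and $v'\in V_b$, and fix an optimal set of cuts.
The $\lambda\theta_h$-neighborhood of a cut has length at most $m$, so it meets at most four blocks of $v$.
With probability at least $\frac12$, none of the at most $4\nu$ affected blocks has its index modulo $q$ in $R_{ab}$.
In that event, consider any $y\in[0\dd qM)$ with $y\bmod q\in R_{ab}$.
The $y$th block of $v$ is $(h,\lambda)$-matched at shift $v'-v$.
By Fact~\ref{fct:basic}\ref{it:round}, Step~2 links $v+ym$ with an element of $V'$ within distance $w$ of $v'+ym$.
Thus, $\dist_G(v+ym,v'+ym)\le3$.
The corresponding tracks of $v$ and $v'$ are therefore linked in Step~3, and $v,v'$ are linked in Step~4.
With high probability, this happens in some repetition.

For (ii), the guarantee of Step~2 gives $\delta_m\le\dist_G$ on $V'$.
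If $v,v'$ are linked while processing $(a,b)$, then their corresponding tracks are at distance at most $\gamma$ in $G'$.
As tuples of vertices of $G$, these tracks are at distance at most $\gamma^{H+1}=\tau/\gamma$.
Hence, $R_{ab}$ is disjoint from $E_{\tau/\gamma}(v,v')$.
The latter set does not depend on $P$ and $P'$.
If it has more than $z/\gamma\ge c\nu\log n$ elements, then $R_{ab}$ meets it with high probability.
A union bound over $v,v',a,b$ and the repetitions proves (ii).

As for the running time, every maximal interval of $U$ has length at least $\ell$.
So $U$ meets $\Oh(|U|/m)$ cells of length $m$ and contains $\Oh(|U|/\theta_h)$ elements of $\Gamma_h$.
The windows in Step~2 lie within distance $\Oh(m)$ of $m$-cells containing active positions, so their union has expected size $\Oh(p|U|)$.
The recursive call thus takes $\Ohtilde(B^3|U|/\sqrt{\nu B^{h-1}})$ time.
Each active position has $\Ohtilde(B)$ elements of $V'$ within distance $w$, and both $M^{1/H}$ and $q$ are $\Ohtilde(B)$.
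The graph $G'$ has size $\Oh(|U|/\theta_h)$, and Step~4 makes at most $q^2$ calls, with $\Oh(q^2|V|)$ tuple entries in total.
The remaining work is therefore $\Ohtilde(B^2|U|/\theta_h)$.
This is within the claimed bound because $\nu=\Ohtilde(B)$ and $\theta_h=B^{h-1}\ge1$.
\end{proof}

We can now complete the algorithm.
Draw $\Theta(\log n)$ independent uniformly random primes $q\in[Q\dd2Q]$, and construct $\mathcal F_{m,q}$ for each of them and each scale $m$.
Take the disjoint union of the incidence graphs of these families, label each $v\in V$ with the tuple of its copies, and return the clustering from Lemma~\ref{lem:tuples}.
Claim~\ref{clm:prime} gives the running time and the first implication in (b).
The string is read only at level $0$, on sets determined by $V$, $\ell$, and the random choices, so the algorithm is non-adaptive.

For the second implication, let $v,v'$ be linked.
In every family $\mathcal F_{m,q}$, they are joined by a chain of at most $\gamma$ sets.
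By Claim~\ref{clm:prime} and~\eqref{eq:triangle}, we have $|E_\tau(v,v')|\le z$ for every scale and every chosen prime.

For a scale $m$, call an integer $y$ \emph{far} if $0\le y<\ell/m-3Q$ and $\delta_m(v+ym,v'+ym)>\tau$.
Such indices belong to $[0\dd qM)$ for every $q\in[Q\dd2Q]$.
If there are at least $2z$ far indices, fix $2z$ of them.
There are $\Omega(Q/\log n)$ primes in $[Q\dd2Q]$, and each difference of two indices has $\Oh(\log n)$ prime divisors.
The expected number of pairs congruent modulo a random $q$ is therefore $\Oh(z^2\log^2n/Q)\le z/2$.
With probability at least $\frac12$, there are fewer than $z$ such pairs, and then $|E_\tau(v,v')|>z$.
Consequently, with high probability, every linked pair has fewer than $2z$ far indices at every scale.

By Claim~\ref{clm:core}, the pair $(W_v\cap(J+v),v'-v)$ is then $(h,\Lambda_1)$-matched for all but $\Oh(Q)$ cells $J$ of each length $m$ that is a scale.
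The same holds for $m>\frac\ell{4Q}$, since only $\Oh(Q)$ intervals $J+v$ of that length meet $W_v$.
Lemma~\ref{lem:cells} now gives $\cut_h^{\Lambda_1}(W_v,v'-v)=\Oh(Q\log n)=\Oh(\nu\gamma\log^4n)$, which proves (b).
\end{proof}

\section{Finding All Good Shifts}\label{sec:shifts}
In this section, we prove Proposition~\ref{prp:shifts} by induction on $h$.
For $h=0$, exact pattern matching~\cite{MP70} finds in $\Oh(r)$ time the shifts in $\Delta$ at which a given $r$-cell matches.
Intersecting these sets over the cells of $S$ takes $\Oh(|S|)$ time.
From now on, $h\ge1$ is fixed and the proposition holds at level $h-1$.

We begin with two tests, each of which returns a set $A\sub\Delta\cap\Gamma_h$.
In both, $r\in[\theta_h\dd B^H]$ is a power of two and $\Delta$ is an interval with $|\Delta|\le r$.
The guarantees hold with high probability for all $s\in\Delta\cap\Gamma_h$.

\begin{lemma}\label{lem:tests}
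For every polylogarithmic $\lambda$, there exist a polylogarithmic $\Lambda$ and the following procedures.
\begin{enumerate}[label={\rm(\alph*)}]
\item $\Match_\lambda(T,\Delta,r)$ takes a non-empty union $T$ of $r$-cells.
It runs in $\Ohtilde(|T|/\theta_h+B^4\sqrt{|T|r/\theta_h})$ time and guarantees
\[(T^{+\Lambda r},s)\text{ is $(h,\lambda)$-matched}\implies s\in A\implies(T,s)\text{ is $(h,\Lambda)$-matched}.\]
\item $\Count_\lambda(T,\Delta,r,\nu)$ takes a non-empty interval $T$ made of $\Ohtilde(1)$ cells of length $r$, and $\nu\in[0\dd2\lambda B]$.
It runs in $\Ohtilde(B^4r/\sqrt{B^h})$ time and guarantees
\[\cut_h^\lambda(T,s)\le\nu\implies s\in A\implies\cut_h^\Lambda(T,s)\le\Lambda\nu.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w=(\lambda+1)\theta_h$.
For (a), split $\Delta^{+w}$ into $\Oh(\lambda)$ intervals of length at most $r$.
Apply Proposition~\ref{prp:shifts} at level $h-1$, with parameter $\lambda+1$, to $T$ and each interval.
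Let $A'$ be the union of the outputs, and return the elements of $\Delta\cap\Gamma_h$ within distance $w$ of $A'$.
Correctness follows from Fact~\ref{fct:basic}\ref{it:round} and Definition~\ref{def:good}.
Beyond the recursive calls, the work is $\Ohtilde(Br/\theta_h)$, which is within the bound because $r\le|T|$.

For (b), let $v=\min T$ and $\ell=|T|$.
If $\nu\ge1$, apply Proposition~\ref{prp:windows}(b) to $V=\{v\}\cup((\Delta\cap\Gamma_h)+v)$, and return the shifts $s\in\Delta\cap\Gamma_h$ for which $v+s$ is linked with $v$.
If $\nu=0$, apply Proposition~\ref{prp:windows}(a) at level $h-1$, with parameter $\lambda+1$, to $V=\{v\}\cup((\Delta^{+w}\cap\Gamma_{h-1})+v)$.
Let $A'$ consist of the shifts $s'$ for which $v+s'$ is linked with $v$, and finish as in (a).
In both cases, the union of the windows has size $\Ohtilde(r)$.
\end{proof}

Let $t=\ceil{2\log n}$.
For $A\sub\Z$, define its set of \emph{alternating sums}
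\[\alt A=\{a_0-a_1+a_2-\cdots+a_{2t}\;:\;a_0,\ldots,a_{2t}\in A\}.\]
Terms may repeat, so $\alt A$ also contains all shorter alternating sums with an odd number of terms.
In particular, $A\sub\alt A$, and $\alt\emptyset=\emptyset$.
For $A\sub\Delta\cap\Gamma_h$, we can compute $\alt A$ in $\Ohtilde(r/\theta_h)$ time using $2t$ Boolean convolutions.

\begin{lemma}\label{lem:alt}
Let $\Delta$ be an interval with $|\Delta|\le r$, where $\theta_h\le r\le n$.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $A\sub\Delta$ and $\cut_h^\lambda(T^{+7t\lambda r},a)\le\nu$ for all $a\in A$, then $\cut_h^{9t\lambda}(T,s)\le3t\nu$ for all $s\in\alt A$.
\item Every sequence $s_1,\ldots,s_t\in\Delta$ has a term $s_i\in\alt{\{s_j:j>i\}}$ and a term $s_{i'}\in\alt{\{s_j:j<i'\}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), let $\sigma_i$ be the sum of the first $i$ terms of an alternating sum equal to $s$.
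Then $|\sigma_i|\le tr$ for even $i$.
Orient each of the $2t+1\le3t$ steps from its even index to its odd index.
Every pair $\Pi_i$ in Lemma~\ref{lem:compose} then has its shift in $A$ and its set contained in $T^{+tr+6t\lambda\theta_h}\sub T^{+7t\lambda r}$.
The claim follows from part (a) of that lemma.

For (b), map each subset of $[1\dd t]$ to its size and the sum of the corresponding terms.
There are at most $(t+1)(tr+1)<2^t$ possible values, so two subsets collide.
Removing their intersection leaves disjoint non-empty sets $P,P'$ with $|P|=|P'|$ and $\sum_{j\in P}s_j=\sum_{j\in P'}s_j$.
Each term of this relation is an alternating sum of the others.
Take $i=\min(P\cup P')$ and $i'=\max(P\cup P')$.
\end{proof}

Now fix the parameter $\lambda$ and the input $r,S,\Delta$ of Proposition~\ref{prp:shifts}.
We define further parameters in the following order, where $c$ is a sufficiently large constant.
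\begin{itemize}
\item $\Lambda_1$ is given by Lemma~\ref{lem:tests} for $\lambda$, and $\lambda_2=9t\Lambda_1$.
\item $\Lambda_2$ is given by Lemma~\ref{lem:tests} for $\lambda_2$.
\item $\kappa=\Lambda_2+7t\Lambda_1$ and $\kappa'=\kappa+\Lambda_1+\lambda$.
\item $\mu=c\,t^3(\Lambda_2+\lambda_2)\lambda_2\kappa'\lambda B$ and $\Lambda_3=c\,t\mu/B$.
\item $\Lambda=9t\Lambda_3+\kappa+\Lambda_1$.
\end{itemize}
All of them are polylogarithmic, except that $B\le\mu=\Ohtilde(B)$.
Let $\bar S=S^{+7t\Lambda_3r}$.
This is a union of $r$-cells with $|\bar S|=\Ohtilde(|S|)$.
Let $m_1$ be the smallest power of two with $\bar S\sub[-m_1\dd m_1)$.
In the rest of this section, we consider only cells of lengths between $\theta_h$ and $m_1$; there are $\Oh(t)$ such lengths.

A cell $J$ is a \emph{witness against $s$} if $((\bar S\cap J)^{+\Lambda_2\theta_h},s)$ is not $(h,\lambda_2)$-matched.
The next procedure verifies one shift or finds a witness against it.
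No single cell is likely to be returned, and this will protect the good shifts from elimination.

\begin{lemma}\label{lem:verify}
Given $s\in\Delta\cap\Gamma_h$, Algorithm~\ref{alg:verify} runs in $\Ohtilde(|S|/B^h+B^4\sqrt{|S|})$ time and returns either $\bot$ or a cell meeting $\bar S$.
With high probability, it returns $\bot$ only if $(\bar S,s)$ is $(h,\Lambda_3)$-good, and any cell it returns is a witness against $s$.
Every fixed cell is returned with probability $\Oh(t/\mu)$.
\end{lemma}

\begin{algorithm}[ht]
\caption{$\Verify(s)$}\label{alg:verify}
\ForEach{\textup{power of two $m\in[\theta_h\dd m_1]$}}{
  Sample each $m$-cell meeting $\bar S$ independently with probability $1/\mu$\;
  $S_m:=$ the part of $\bar S$ covered by the sampled $m$-cells\;
  $F:=\{[-m_1\dd m_1)\}$\;
  \For{$\ell:=m_1,\frac12m_1,\ldots,m$}{
    $F':=\{J: J\text{ is a half of an interval in $F$ and }S_m\cap J\ne\emptyset\}$\;
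    $F:=\{J\in F':\Match_{\lambda_2}(S_m\cap J,\{s\},\theta_h)=\emptyset\}$\;\label{ln:test}
    \If{$|F|\ge\mu$}{\Return a uniformly random element of $F$\;\label{ln:many}}
  }
  \If{$F\ne\emptyset$}{\Return any element of $F$\;\label{ln:leaf}}
}
\Return $\bot$\;
\end{algorithm}

\begin{proof}
A returned cell $J$ has failed the test in Line~\ref{ln:test}.
Since $S_m\sub\bar S$, Lemma~\ref{lem:tests}(a) shows that $J$ is a witness against $s$.
For each $m$, a fixed cell is returned in Line~\ref{ln:many} with probability at most $1/\mu$.
It is returned in Line~\ref{ln:leaf} only if it was sampled, which also has probability $1/\mu$.
This proves the last assertion.

If the algorithm returns $\bot$, then every sampled $m$-cell lies in a cell that passed the test for $S_m$.
Hence, $(\bar S\cap J,s)$ is $(h,\Lambda_2)$-matched for every sampled cell $J$.
If more than $\frac13ct\mu$ cells violate this condition, then one of them is sampled with high probability.
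Otherwise, Lemma~\ref{lem:cells} gives $\cut_h^{\Lambda_2}(\bar S,s)\le ct\mu=\Lambda_3B$.
As $\Lambda_2\le\Lambda_3$, the pair $(\bar S,s)$ is then $(h,\Lambda_3)$-good.

The set $S_m$ is a union of $\theta_h$-cells, which can be listed in $\Ohtilde(|\bar S|/r+|S_m|/\theta_h)$ time.
Each execution of Line~\ref{ln:test} makes at most $2\mu$ calls on disjoint subsets of $S_m$.
By the Cauchy--Schwarz inequality, they take $\Ohtilde(|S_m|/\theta_h+B^4\sqrt{\mu|S_m|})$ time in total.
The claimed bound follows from $\Exp|S_m|=|\bar S|/\mu$, Jensen's inequality, $\mu\theta_h\ge B^h$, and $r\ge B^h$.
\end{proof}

\subsection{Proof of Proposition~\ref{prp:shifts}}

\paragraph*{Algorithm}
We run $\Theta(\log n)$ independent trials of Algorithm~\ref{alg:trial} and return the union of their outputs.
A trial maintains a set $\mathcal C$ of candidates and a set $\mathcal V$ of verified shifts.

\begin{algorithm}[ht]
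\caption{A single trial}\label{alg:trial}
$\mathcal C:=\Delta\cap\Gamma_h$; $\mathcal V:=\emptyset$\;
\While{\textup{there is $s\in\mathcal C\sm\alt{\mathcal V}$}}{
  $J:=\Verify(s)$\;
  \lIf{$J=\bot$}{$\mathcal V:=\mathcal V\cup\{s\}$}
  \Else{
    \If{$|J|<r$}{
      $W:=$ the $r$-cell containing $J$\;
      \ForEach{$\nu\in\{0,1,2,4,8,\ldots\}$ \textup{with} $\nu\le2\lambda B$}{$A_\nu:=\Count_\lambda(W^{+\kappa r},\Delta,r,\nu)$\;}
    }
    \lElseIf{$|\bar S\cap J|\le|\bar S|/B$}{$A_0:=\Match_\lambda((\bar S\cap J)^{+\kappa r},\Delta,r)$}
    \lElse{$A_0:=\emptyset$}
    \If{\textup{some set $A_\nu$ computed in this iteration satisfies $s\notin\alt{A_\nu}$}}{
      $\mathcal C:=\mathcal C\cap A_\nu$ for the largest such $\nu$\;
    }
    \lElse{$\mathcal C:=\emptyset$}
  }
}
\Return $\alt{\mathcal V}\cap\Delta$\;
\end{algorithm}

\begin{claim}\label{clm:rounds}
Every trial performs fewer than $2t$ iterations, even if its subroutines err.
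\end{claim}
\begin{proof}
A shift added to $\mathcal V$ is not an alternating sum of the shifts added earlier.
By Lemma~\ref{lem:alt}(b), fewer than $t$ iterations have $J=\bot$.
An iteration with $J\ne\bot$ ends with $s\notin\alt{\mathcal C}$, and all later shifts are picked from $\mathcal C$.
So its shift is not an alternating sum of later ones.
By Lemma~\ref{lem:alt}(b) again, there are fewer than $t$ such iterations.
\end{proof}

\paragraph*{Correctness}
By Lemma~\ref{lem:verify}, with high probability every $a\in\mathcal V$ satisfies $\cut_h^{\Lambda_3}(\bar S,a)\le\Lambda_3B$.
Lemma~\ref{lem:alt}(a) then gives $\cut_h^{9t\Lambda_3}(S,s)\le3t\Lambda_3B$ for every $s\in\alt{\mathcal V}$.
Thus, $(S,s)$ is $(h,\Lambda)$-good for every returned shift $s$.
The returned shifts belong to $\Gamma_h$ because $\mathcal V\sub\Gamma_h$.

Conversely, fix $s^*\in\Delta\cap\Gamma_h$ such that $(S^{+\Lambda r},s^*)$ is $(h,\lambda)$-good.
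A trial ends with $\mathcal C\sub\alt{\mathcal V}$, so it returns $s^*$ unless $s^*$ is removed from $\mathcal C$.
It suffices to show that $s^*$ is removed with probability at most $\frac12$.

Let $C^*$ be an optimal set of cuts for $(S^{+\Lambda r},s^*)$, so that $|C^*|\le\lambda B$.
For a cell $J$, let $g(J)=|C^*\cap J^{+\kappa'r}|$.
The other cuts are at distance more than $\lambda\theta_h$ from the interval $J^{+(\kappa+\Lambda_1)r}$.
Since $\bar S^{+(\kappa+\Lambda_1)r}\sub S^{+\Lambda r}$, we obtain
\begin{equation}\label{eq:local}
\cut_h^\lambda\big((\bar S\cap J)^{+(\kappa+\Lambda_1)r},s^*\big)\le g(J).
\end{equation}
Consider an iteration with shift $s$.
Call a cell $J$ \emph{harmful} if one of the following holds:
\begin{enumerate}[label={\rm(\roman*)}]
\item $|J|\ge r$ and $|\bar S\cap J|>|\bar S|/B$;
\item $|J|\ge r$ and $g(J)>0$;
\item $|J|<r$, the cell $J$ is a witness against $s$, and the $r$-cell $W\supseteq J$ satisfies
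\[\cut_h^{\lambda_2}(W^{+\Lambda_2r},s)\le2\lambda_2\,g(W).\]
\end{enumerate}
The set of harmful cells is determined before the call to $\Verify(s)$.

\begin{claim}\label{clm:few}
There are $\Oh(t(\Lambda_2+\lambda_2)\lambda_2\kappa'\lambda B)$ harmful cells.
\end{claim}
\begin{proof}
We count the harmful cells of one length.
Fewer than $B$ of them satisfy (i).
A cut contributes to $g(J)$ for $\Oh(\kappa')$ cells $J$ of any fixed length at least $r$.
Hence, $\Oh(\kappa'\lambda B)$ cells satisfy (ii), and $\sum_Wg(W)=\Oh(\kappa'\lambda B)$, where $W$ ranges over all $r$-cells.

For (iii), fix $W$ and a set of at most $2\lambda_2g(W)$ cuts for $(W^{+\Lambda_2r},s)$.
If $J\sub W$ is farther than $(\Lambda_2+\lambda_2)\theta_h$ from all these cuts, then $(J^{+\Lambda_2\theta_h},s)$ is $(h,\lambda_2)$-matched, so $J$ is not a witness.
As cells have length at least $\theta_h$, the cell $W$ contains $\Oh((\Lambda_2+\lambda_2)\lambda_2g(W))$ witnesses of each length.
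Summing over $W$ and over the $\Oh(t)$ lengths proves the claim.
\end{proof}

\begin{claim}\label{clm:survive}
Suppose that $\Verify(s)$ returns a witness $J$ against $s$ that is not harmful, and that the subsequent calls to $\Match$ or $\Count$ are correct.
Then the iteration does not remove $s^*$ from~$\mathcal C$.
\end{claim}
\begin{proof}
Let $T=(\bar S\cap J)^{+\Lambda_2r}$ if $|J|\ge r$, and let $T=W^{+\Lambda_2r}$ otherwise.
Since (i) does not hold, the algorithm runs its tests on $T^{+7t\Lambda_1r}$.
By Lemma~\ref{lem:tests}, every $a\in A_\nu$ satisfies $\cut_h^{\Lambda_1}(T^{+7t\Lambda_1r},a)\le\Lambda_1\nu$.
Lemma~\ref{lem:alt}(a) therefore yields
\begin{equation}\label{eq:closure}
s\in\alt{A_\nu}\implies\cut_h^{\lambda_2}(T,s)\le\lambda_2\nu.
\end{equation}

Suppose that $|J|\ge r$.
Since $J$ is a witness, $(T,s)$ is not $(h,\lambda_2)$-matched, and~\eqref{eq:closure} gives $s\notin\alt{A_0}$.
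Since $g(J)=0$, inequality~\eqref{eq:local} and Lemma~\ref{lem:tests}(a) give $s^*\in A_0$.

Now suppose that $|J|<r$.
The cell $W$ meets $\bar S$, so $W\sub\bar S$.
Let $\nu^*$ be the smallest value in $\{0,1,2,4,\ldots\}$ that is at least $g(W)$.
Then $\nu^*\le2g(W)\le2\lambda B$, so $A_{\nu^*}$ is computed.
Since (iii) does not hold, \eqref{eq:closure} gives $s\notin\alt{A_{\nu^*}}$.
The algorithm thus selects some $\nu\ge\nu^*\ge g(W)$.
By~\eqref{eq:local} and Lemma~\ref{lem:tests}(b), we have $s^*\in A_\nu$.
\end{proof}

Every call to $\Verify$ uses fresh randomness.
By Lemma~\ref{lem:verify} and Claims~\ref{clm:rounds} and~\ref{clm:few}, the probability that a trial ever receives a harmful cell is
\[2t\cdot\Oh\big(t(\Lambda_2+\lambda_2)\lambda_2\kappa'\lambda B\big)\cdot\Oh(t/\mu)=\Oh(1/c),\]
which is at most $\frac14$ for sufficiently large $c$.
With high probability, no subroutine errs.
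By Claim~\ref{clm:survive}, each trial returns $s^*$ with probability at least $\frac12$.
After $\Theta(\log n)$ trials, all such shifts $s^*$ are returned with high probability.

\paragraph*{Running time}
By Claim~\ref{clm:rounds}, there are $\Ohtilde(1)$ iterations in total, so it suffices to bound each operation by $\Ohtilde(|S|/B^h+B^4\sqrt{|S|r/B^h})$.
For $\Verify$, this follows from Lemma~\ref{lem:verify} and $r\ge B^h$.
The call to $\Match$ in Algorithm~\ref{alg:trial} involves a set of size $\Oh(\kappa|\bar S|/B)=\Ohtilde(|S|/B)$.
By Lemma~\ref{lem:tests}(a) and $B\theta_h=B^h$, it meets the bound.
A call to $\Count$ takes $\Ohtilde(B^4r/\sqrt{B^h})$ time, and computing a set of alternating sums takes $\Ohtilde(Br/B^h)$ time.
Both are within the bound because $r\le|S|$.
Finally, the unions of $r$-cells are constructed in $\Ohtilde(|S|/r)=\Ohtilde(|S|/B^h)$ time.

This completes the induction and the proof of Proposition~\ref{prp:shifts}.\qed

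\section{Lower Bound}\label{sec:lb}
The lower bound applies the random-shift argument of Batu et al.~\cite{BEKMRRS03} to many independent blocks.
Related lower bounds appear in~\cite{AN10,GKKS22}.
We include a proof because we need the statement for adaptive algorithms and all $k$ and $K$.

\begin{theorem}\label{thm:lb}
Let $1\le k\le K\le\frac n{40}$.
Every algorithm that solves the $k$ vs $K$ gap edit distance problem on binary strings of length $n$ with probability at least $\frac23$ makes $\Omega(\frac nK+\sqrt{nk/K})$ queries in the worst case.
\end{theorem}
\begin{proof}
Let $\ell=40K$, $m=\floor{n/\ell}$, and $w=\floor{\frac k{2m}}+1\le\ell$.
Since $m\sqrt w\ge\max(m,\sqrt{mk/2})$, it suffices to rule out algorithms making at most $\frac1{50}m\sqrt w$ queries.
Our strings are $X=X_1\cdots X_m$ and $Y=Y_1\cdots Y_m$, with blocks of length $\ell$, padded with zeros to length $n$.

\paragraph*{YES Case}
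In the distribution $\mathcal D$, the blocks $X_i$ are independent and uniformly random.
The block $Y_i$ is the cyclic rotation of $X_i$ by an independent uniformly random $\delta_i\in[0\dd w)$.
Then $\ED(X,Y)\le2m(w-1)\le k$.

\paragraph*{NO Case}
The distribution $\mathcal D_i$ is the same, except that $Y_i$ is an independent uniformly random string and $\delta_i$ is unused.
A string within edit distance $2K$ of $X_i$ is described by at most $42K$ steps.
At most $2K$ of them are edits, of four possible kinds, and the others copy a character.
Hence, there are at most $\sum_{j\le2K}\binom{42K}j4^j\le(84e)^{2K}\le2^{16K}$ such strings.
With probability at least $1-2^{-24}$, we thus have $\ED(X_i,Y_i)>2K$.
Undoing the rotations of the other blocks costs at most $k$, and removing a common prefix or suffix preserves edit distance.
In that event, $\ED(X,Y)>2K-k\ge K$.

\paragraph*{Indistinguishability}
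Choose $i$ so that the expected number of queries to $X_i$ and $Y_i$ under $\mathcal D$ is at most $\frac1{50}\sqrt w$.
Modify the algorithm to return NO when it is about to exceed $\frac15\sqrt w$ such queries.
By Markov's inequality, it still returns YES with probability at least $\frac23-\frac1{10}$ under $\mathcal D$.

Say that a run has a \emph{collision} if it queries a position of $X_i$ and a position of $Y_i$ that correspond under the rotation by $\delta_i$.
Under $\mathcal D_i$, the run is independent of $\delta_i$, so a collision has probability at most $(\frac15\sqrt w)^2/w=\frac1{25}$.
For fixed $\delta_i$ and fixed random choices of the algorithm, every transcript without a collision has the same probability under $\mathcal D$ and $\mathcal D_i$.
Indeed, in both cases the distinct positions read in $X_i$ and $Y_i$ hold independent uniform bits.
The modified algorithm, and hence also the original one, therefore returns YES under $\mathcal D_i$ with probability at least $\frac23-\frac1{10}-\frac1{25}>\frac12$.
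A correct algorithm does so with probability at most $\frac13+2^{-24}$, a contradiction.
\end{proof}

\end{document}
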